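# One stabilization is enough for families of surfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider a connected surface in a smooth 4-manifold $X$ whose meridian is null homotopic in the complement. We show that the homotopy fiber of the map from the space of such embeddings to the limit of the Goodwillie–Weiss tower is killed by a single connected sum with an $S^2$-bundle over $S^2$. In particular, a family of such closed surfaces that is trivial as a formally smooth family of topological embeddings becomes smoothly trivial after one stabilization, however many parameters it has. This is an analogue for families of a theorem of Auckly, Kim, Melvin, Ruberman and Schwartz. If $\pi_1X$ is finite, only a finitely generated quotient of each homotopy group of the embedding space survives one stabilization, although these groups can have infinite rank. The main tool is the space level light bulb trick of Kosanović and Teichner, which we apply to families that have no common dual.

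**Contents.** 1. Introduction and survey of results. 2. Preliminaries. 3. Spaces of surfaces with a common dual. 4. Spaces of circles in the complement of a surface. 5. From immersed duals to a common dual. 6. On homotopy groups of spaces of surfaces. A. On homotopy limits of punctured cubes.

## 1 Introduction and survey of results

### 1.1 A space level "one is enough" theorem

Fix a compact connected smooth 4-manifold $X$ with nonempty boundary, a compact surface $\Sigma$ with components $\Sigma_1,\dots,\Sigma_m$, and a neat embedding $U\colon\Sigma\hookrightarrow X$. Let $\mathrm{Emb}(\Sigma,X)$ be the space of neat smooth embeddings that agree with $U$ on $\partial\Sigma$, based at $U$. Nothing is assumed orientable, and $\Sigma$ may be closed. For closed 4-manifolds see Remark 4.4.

> **(1.1)** In the *setting with immersed duals* we are given smooth maps $G_1,\dots,G_m\colon S^2\to\operatorname{int}X$ such that $G_i$ meets $U(\Sigma)$ exactly once, transversely, at a point $U(p_i)$ with $p_i\in\Sigma_i$. We put $w_i:=\langle w_2(TX),G_i\rangle\in\mathbb Z/2$.

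Such maps exist precisely when the meridians of $U(\Sigma)$ are null homotopic in its complement. The $G_i$ need not be embedded or disjoint, and other embeddings of $\Sigma$ may intersect them arbitrarily. We write $\mathrm{Emb}^\flat(\Sigma,X)$ for the subspace of embeddings that admit some immersed duals with the same parities $w_1,\dots,w_m$. It is a union of path components.

Let $W_i$ be $S^2\times S^2$ if $w_i=0$, and the nontrivial $S^2$-bundle over $S^2$ if $w_i=1$. The *stabilization* of $X$ is the boundary connected sum
$$X\subset X^{\mathrm{st}}:=X\,\natural\,(D^4\,\#\,W_1\,\#\cdots\#\,W_m),$$
taken away from $U(\partial\Sigma)$. For a connected surface it has a single new summand.

Auckly, Kim, Melvin, Ruberman and Schwartz [AKMRS19] proved that homologous surfaces of the same genus with simply connected complements become isotopic after one such stabilization. For families there are many more exotic phenomena. Auckly and Ruberman [AR25] found, for every $k\ge1$, topologically trivial $\mathbb Z^\infty$ summands in $\pi_k$ of spaces of embedded spheres. From their construction they deduced that a subgroup of infinite rank dies after one stabilization. The problem we address is whether one stabilization is enough for families in general. We know of no earlier bound on the number of stabilizations needed, even for loops.

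Some families are nontrivial for reasons of homotopy theory, which stabilization need not remove. To set these aside we use the tower of Goodwillie and Weiss and the map
$$\eta\colon \mathrm{Emb}(\Sigma,X)\longrightarrow T_\infty\mathrm{Emb}(\Sigma,X)=\operatorname{holim}_r T_r\mathrm{Emb}(\Sigma,X),$$
which records the effect of an embedding on framed configuration spaces. Since the codimension is two, the convergence theorem of Goodwillie, Klein and Weiss does not apply. Indeed, $\eta$ can have noncontractible homotopy fibers in our setting (Remark 6.2).

Call a based map *null* if its composite with every map from a CW complex is homotopic to the constant map at the basepoint.

**Theorem A** (One is enough for families). *In the setting with immersed duals (1.1), the stabilization map*
$$\operatorname{hofib}_U\big(\mathrm{Emb}^\flat(\Sigma,X)\to T_\infty\mathrm{Emb}(\Sigma,X)\big)\longrightarrow\operatorname{hofib}_U\big(\mathrm{Emb}(\Sigma,X^{\mathrm{st}})\to T_\infty\mathrm{Emb}(\Sigma,X^{\mathrm{st}})\big)$$
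*is null. In particular:*

1. *Let $P$ be any CW complex and $K\colon P\to\mathrm{Emb}^\flat(\Sigma,X)$ a family such that $\eta K$ is homotopic to the constant map $\eta(U)$. Then $K$ is homotopic in $\mathrm{Emb}(\Sigma,X^{\mathrm{st}})$ to the constant family $U$.*
2. *For all $k\ge1$, the kernel of $\pi_k\eta$ maps trivially to $\pi_k\mathrm{Emb}(\Sigma,X^{\mathrm{st}})$. Moreover, the stabilization of every class in $\pi_kT_\infty\mathrm{Emb}(\Sigma,X)$ comes from $\pi_k\mathrm{Emb}(\Sigma,X^{\mathrm{st}})$.*

For closed $\Sigma$ there is a sufficient condition that does not mention the tower. A *formally smooth embedding* consists of a locally flat topological embedding, a vector bundle monomorphism $T\Sigma\to TX$ covering it, and a homotopy of microbundle maps from this monomorphism to the topological derivative. These form a space $\mathrm{Emb}^f(\Sigma,X)$ [KnK24, §3], which is what smoothing theory would predict for the space of smooth embeddings.

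**Corollary B.** *In the setting (1.1) with $\Sigma$ closed, a family in $\mathrm{Emb}^\flat(\Sigma,X)$ that is homotopic to $U$ through formally smooth embeddings is homotopic to $U$ in $\mathrm{Emb}(\Sigma,X^{\mathrm{st}})$.*

**Remark 1.1.** Theorem A gives information about every class $\alpha\in\pi_k\mathrm{Emb}(\Sigma,X)$. Suppose $\Sigma$ is connected and $w_1=0$. Let $s(\alpha)\le\infty$ be the least number of $S^2\times S^2$ summands that kill $\alpha$, and $t(\alpha)$ the least number that kill $\eta(\alpha)$. Naturality of $\eta$ and Theorem A, applied after $t(\alpha)$ stabilizations, give
$$t(\alpha)\le s(\alpha)\le t(\alpha)+1 .$$
Thus homotopy theory determines the number of stabilizations up to an error of one, in all degrees and for all fundamental groups.

### 1.2 Applications to homotopy groups

In a given degree an explicit finite stage of the tower suffices. It does not depend on $X$ or on the genus of $\Sigma$.

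**Theorem C.** *In the setting (1.1), let $k\ge1$ and $r\ge k+2+m\binom{k+5}{2}$. Then every class in the kernel of $\pi_k\mathrm{Emb}(\Sigma,X)\to\pi_kT_r\mathrm{Emb}(\Sigma,X)$ vanishes in $\pi_k\mathrm{Emb}(\Sigma,X^{\mathrm{st}})$.*

This has a consequence with no triviality hypothesis on the families.

**Theorem D.** *In the setting (1.1), assume that $\pi_1X$ is finite. Then for every $k\ge1$ the image of*
$$\pi_k\mathrm{Emb}(\Sigma,X)\longrightarrow\pi_k\mathrm{Emb}(\Sigma,X^{\mathrm{st}})$$
*is finitely generated. For $k=1$ it is virtually polycyclic.*

So the behavior that Auckly and Ruberman observed in their examples is forced. Under these hypotheses, every subgroup of $\pi_k\mathrm{Emb}(\Sigma,X)$ dies after one stabilization up to a finitely generated quotient.

**Remark 1.2.** The hypothesis of Corollary B asks for more than a topological null homotopy. We do not claim that all topologically trivial families die in $X^{\mathrm{st}}$; for finite $\pi_1X$, Theorem D gives this modulo a finitely generated group. Also, Theorem A compares a family with a constant one. For two arbitrary families over an $n$-dimensional base we obtain the bound $n+1$, see Corollary 5.3.

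## 2 Preliminaries

### 2.1 Outline

The proof of Theorem A has three steps. Below, "the fiber" means the homotopy fiber of $\eta$.

**Light bulb tricks.** Suppose that all our surfaces have the same framed embedded dual sphere. Following Kosanović and Teichner [KT21], we do surgery on the dual, so that each surface acquires a piece of boundary in the interior of the 4-manifold. We then let this piece move. This exhibits our space as the fiber of a restriction map to a space of thickened 1-manifolds.

For disks in [KT21] the total space is a contractible space of half-disks. Here it is not contractible, but a puncture in the surface can be pushed out through the free boundary. This is enough to make the fiber contractible (Section 3).

**Drilling out circles.** The fiber does not change when a circle disjoint from $U$ is removed from the 4-manifold (Section 4). This is where we need the meridians to be null homotopic. Puncturing the surface attaches 2-cells to its complement along meridians, and the null homotopies allow us to retract these cells.

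**Moving the surgery circle.** Stabilization is surgery on a small circle. By the second step, its effect on the fiber can be computed from any circle isotopic to that one in the complement of $U$. We choose a meridian. Surgery on a meridian creates a common dual, so the stabilization map factors through the contractible space of the first step (Section 5).

In Section 6 we run the same argument with finitely many punctures to prove Theorems C and D.

### 2.2 Punctured surfaces and embedding calculus

We use without further comment that restricting embeddings to a compact submanifold is a fibration [Pal60, Cer61].

**Diagrams.** A *diagram* $Y$ is a covariant functor $S\mapsto Y_S$ from the finite subsets of $\{0,1,2,\dots\}$ to spaces. A basepoint of $Y$ is a point of $Y_\emptyset$. With $[n]=\{0,\dots,n\}$, put
$$L_nY:=\operatorname*{holim}_{\emptyset\ne S\subseteq[n]}Y_S,\qquad L_\infty Y:=\operatorname*{holim}_nL_nY,\qquad \Phi_nY:=\operatorname{hofib}(Y_\emptyset\to L_nY)\quad(0\le n\le\infty).$$
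We use three properties.

- $Y$ *converges* if $Y_\emptyset\to L_\infty Y$ is a weak equivalence.
- A based diagram $Y$ has *exponent* $\le a$ if $\pi_j\Phi_{n+a}Y\to\pi_j\Phi_nY$ is trivial for all $n\ge0$ and $j\ge1$.
- $Y$ *splits* if for each $n\ge0$ there are a functor $Y'$ on the subsets of $[n]$ and natural maps $Y_{S\cup\{n+1\}}\to Y'_S$ such that the composites $Y_S\to Y'_S$ are weak equivalences for all $S\subseteq[n]$.

The following formal facts are proved in Appendix A.

**Lemma 2.1.**

(a) *A split diagram converges, and has exponent $\le1$ at every basepoint.*

(b) *Let $Y\to Y''$ be an objectwise fibration, and let $Y^y$ be the diagram of fibers over the images of $y\in Y''_\emptyset$. For a basepoint over $y$ there are fibration sequences*
$$\Phi_nY^y\to\Phi_nY\to\Phi_nY''\qquad(n\le\infty),$$
*natural in $n$. If $Y''$ is constant, the first map is a weak equivalence. If $Y^y$ and $Y''$ have exponents $\le a'$ and $\le a''$, then $Y$ has exponent $\le a'+a''$.*

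(c) *If in (b) the diagram $Y^y$ converges for every $y\in Y''_\emptyset$, then $\Phi_\infty Y\to\Phi_\infty Y''$ is a weak equivalence. If $Y''$ also converges, then so does $Y$.*

(d) *Convergence and exponents are invariant under objectwise weak equivalences. A homotopy limit of convergent diagrams converges.*

(e) *If a map of diagrams is $r$-connected at every $S\neq\emptyset$, it induces an $(r-n)$-connected map on $L_n$. If it is also $r$-connected at $\emptyset$, it induces an $(r-n-1)$-connected map on $\Phi_n$.*

**Punctures.** Choose disjoint charts $\mathbb R^2\times\mathbb R^2\subset\operatorname{int}X$ centered at the points $U(p_i)$, each meeting $U(\Sigma)$ in $\mathbb R^2\times0$. Let $B\subset X$ be the union of the $m$ copies of $D^2\times D^2$, and let $D:=U^{-1}(B)$.

Choose pairwise disjoint sets $A_0,A_1,\dots\subset\operatorname{int}\Sigma\setminus D$, each consisting of one closed disk in every component of $\Sigma$. For finite $S$ put
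$$\Sigma_S:=\Sigma\setminus\bigcup_{j\in S}\operatorname{int}A_j .$$
For a 4-manifold $Z$ in which $\Sigma$ is neatly embedded by $U$, restriction of embeddings defines a diagram
$$E(Z)_S:=\mathrm{Emb}(\Sigma_S,Z).$$
Here the boundary condition is imposed only on $\partial\Sigma$, and the rest of $\Sigma_S$ moves freely in $\operatorname{int}Z$. The subdiagram $E^\flat(Z)$ is obtained by replacing the value at $\emptyset$ with $\mathrm{Emb}^\flat(\Sigma,Z)$.

**The tower.** Recall that $T_r\mathrm{Emb}(\Sigma,Z)$ is the homotopy limit of $\mathrm{Emb}(V,Z)$ over the open sets $V\subseteq\Sigma$ that consist of a collar of $\partial\Sigma$ and at most $r$ open disks. The same definition applies to $\Sigma_S$ after deleting its free boundary, which does not change the weak homotopy type of the embedding space. We need the following results.

**Theorem 2.2** (Goodwillie, Klein, Weiss). *Let $Z$ be a 4-manifold as above and $r\ge1$.*

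1. *For $n\ge r$, the map $T_r\mathrm{Emb}(\Sigma,Z)\to\operatorname{holim}_{\emptyset\ne S\subseteq[n]}T_r\mathrm{Emb}(\Sigma_S,Z)$ is a weak equivalence* [Wei99, Thm. 6.1 and §10].
2. *If $V$ is obtained from a collar of $\partial\Sigma$ by attaching handles of index $\le1$, then $\mathrm{Emb}(V,Z)\to T_r\mathrm{Emb}(V,Z)$ is $r$-connected* [GW99, §2], [GK15]; *see also* [KnK24, §2].
3. *Let $Q$ be a closed 1-manifold, let $J_0,\dots,J_r\subset Q$ be pairwise disjoint finite unions of closed intervals, and put $Q_R:=Q\setminus\bigcup_{j\in R}\operatorname{int}J_j$. For any 4-manifold $C$ without boundary, the map*
$$\mathrm{Emb}(Q,C)\to\operatorname*{holim}_{\emptyset\ne R\subseteq[r]}\mathrm{Emb}(Q_R,C)$$
*is $r$-connected* [GK15], [GW99, §2].

The connectivity in (2) and (3) is the general estimate $3-d+(r+1)(d-q-2)$ for ambient dimension $d=4$ and handle index $q=1$.

**Corollary 2.3.** *There is a zigzag of weak equivalences between $T_\infty\mathrm{Emb}(\Sigma,Z)$ and $L_\infty E(Z)$, under $\mathrm{Emb}(\Sigma,Z)$ and natural in $Z$. If $k\geq 1$ and $r\ge n+k+1$, then a class in $\pi_k\mathrm{Emb}(\Sigma,Z)$ that vanishes in $\pi_kT_r\mathrm{Emb}(\Sigma,Z)$ also vanishes in $\pi_kL_nE(Z)$.*

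*Proof.* Consider the maps
$$T_r\mathrm{Emb}(\Sigma,Z)\longrightarrow L_n\big(S\mapsto T_r\mathrm{Emb}(\Sigma_S,Z)\big)\longleftarrow L_nE(Z).$$
For $S\ne\emptyset$ every component of $\Sigma_S$ has free boundary, so Theorem 2.2(2) applies to $\Sigma_S$. By Lemma 2.1(e) the right map is $(r-n)$-connected, which gives the second claim. For $r=n=\infty$ the right map is a homotopy limit of weak equivalences, and so is the left map by Theorem 2.2(1). ∎

Theorem A thus asserts that $\Phi_\infty E^\flat(X)\to\Phi_\infty E(X^{\mathrm{st}})$ is null.

**Surgery.** Given a framed sphere $c\colon S^p\times\mathbb R^q\hookrightarrow\operatorname{int}Z$ with $p+q=4$, we define
$$Z_c:=\big(Z\setminus c(S^p\times0)\big)\cup\big(\mathbb R^{p+1}\times S^{q-1}\big),\qquad c(x,tv)\sim(tx,v)\quad\text{for }t>0,\ v\in S^{q-1}. \tag{2.1}$$
The same notation is used for several disjoint spheres. In this model the complement of the sphere is an open subset of both $Z$ and $Z_c$.

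### 2.3 History

The theorem of [AKMRS19] is proved by producing a common dual after stabilization and applying Gabai's light bulb theorem [Gab20]. Our argument follows the same overall plan. Hayden, Kang and Mukherjee [HKM23] showed that the choice between the two sphere bundles matters in that theorem. Galvin, Orson and Powell [GOP26] study when topologically isotopic surfaces are stably isotopic. Cha and Kim [CK26] show that no stabilization is needed if there is a dual in the boundary. These results concern path components. For higher homotopy groups the closest work is [AR25], where the lack of general stable triviality theorems is pointed out for families of diffeomorphisms.

The passage to a free boundary is Cerf's half-disk trick [Cer68, App.], in the general form given to it in [KT21]. Section 3 and Lemma 5.2 are adapted from [KT21, §3]. Changing the description of a stabilization by moving the surgery circle goes back to Wall [Wal64].

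The principle that the failure of embedding calculus is insensitive to modifications in codimension at least three comes from Knudsen and Kupers [KnK24] and from Krannich and Kupers [KrK22]. The latter use it to show that in dimensions $\ge5$ the Disc-structure space depends only on the tangential 2-type. Proposition 4.3 is a statement of this kind for surfaces in 4-manifolds. Tillmann and Weiss [TW15] recover the complement of a submanifold as a homotopy limit in codimension $\ge3$, and Lemma 4.1 is a counterpart in codimension two. Models of the tower by punctured embeddings are due to Goodwillie.

**Example 2.4.** Let $\Sigma=D^2$. Then $\Sigma_{\{0\}}$ and $\Sigma_{\{1\}}$ are collars, and $\Sigma_{\{0,1\}}$ is a collar with one 1-handle. Hence $L_1E(X)$ is the loop space of a space of thickened arcs, like the target of the foliation map of [KT21]. In the presence of a boundary dual, their theorem detects all families by loops of thickened arcs. With only an immersed dual we use more punctures and one stabilization.

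## 3 Spaces of surfaces with a common dual

In this section $Z$ is a compact 4-manifold and $U\colon\Sigma\hookrightarrow Z$ is neat. Let $\Gamma=\Gamma_1\sqcup\dots\sqcup\Gamma_m\subset\operatorname{int}Z$ be disjoint embedded 2-spheres with trivial normal bundles, such that $\Gamma_i$ meets $U(\Sigma)$ transversely and only at $U(p_i)$. Consider the subdiagram of $E(Z)$ given by
$$E^\Gamma_S:=\big\{e\in\mathrm{Emb}(\Sigma_S,Z)\;:\;e|_D=U|_D,\ \ e^{-1}(\Gamma)=\{p_1,\dots,p_m\}\big\}.$$

**Proposition 3.1.** *The space $\Phi_\infty E^\Gamma$ is weakly contractible, and $E^\Gamma$ has exponent $\le1$.*

### 3.1 From a dual to a free boundary

Choose disjoint tubular neighborhoods $S^2\times\mathbb R^2$ of the $\Gamma_i$, each meeting $U(\Sigma)$ in a single fiber $\{x_0\}\times\mathbb R^2\subset U(D)$. Let $Z':=Z_\Gamma$ be the surgery (2.1). It is the union of $Z\setminus\Gamma$ and $m$ circles $0\times S^1$.

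Let $\Sigma'$ be obtained from $\Sigma$ by replacing each $p_i$ with a boundary circle, using the polar coordinates $(t,v)\in[0,\infty)\times S^1$ of the fiber. The disks $D$ become annuli $D'\subset\Sigma'$. By (2.1), near the new boundary $U$ is given by
$$(t,v)\mapsto(tx_0,v)\in\mathbb R^3\times S^1 .$$
So it extends to an embedding $U'\colon\Sigma'\hookrightarrow Z'$, which takes the new boundary onto the circles $0\times S^1\subset\operatorname{int}Z'$.

Let $H_S:=\mathrm{Emb}(\Sigma'_S,Z')$, where the new boundary is free to move in $\operatorname{int}Z'$. This diagram plays the role of the space of half-disks.

**Lemma 3.2.** *The diagram $E^\Gamma$ is isomorphic to the diagram of fibers over $U'|_{D'}$ of the restriction fibrations $H_S\to\mathrm{Emb}(D',\operatorname{int}Z')$.*

*Proof.* An element of $E^\Gamma_S$ maps $\Sigma_S\setminus\{p_1,\dots,p_m\}$ into $Z\setminus\Gamma\subset Z'$. It extends by $U'$ to an embedding of $\Sigma'_S$.

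Conversely, let $e'\in H_S$ agree with $U'$ on $D'$. The circles $0\times S^1$ are the image of the new boundary, so by injectivity $e'$ maps the rest of $\Sigma'_S$ into $Z\setminus\Gamma$. Hence $e'$ comes from a unique element of $E^\Gamma_S$.

On $\Sigma_S\setminus\operatorname{int}D$ corresponding embeddings are the same map to $Z\setminus\Gamma$. So this bijection is a homeomorphism, and it is natural in $S$. ∎

### 3.2 Pushing out a puncture

**Lemma 3.3.** *The diagram $H$ splits.*

*Proof.* Fix $n$. In each component of $\Sigma'$ choose an embedded arc from the disk of $A_{n+1}$ to the new boundary circle, avoiding $A_0,\dots,A_n$ and $\partial\Sigma$. Remove from $\Sigma'$ a thin open neighborhood of $A_{n+1}$ and these arcs, and smooth the corners. Call the result $\Sigma''$.

For $S\subseteq[n]$ we have
$$\Sigma''_S\subset\Sigma'_{S\cup\{n+1\}}\subset\Sigma'_S .$$
The surface $\Sigma'_S$ is obtained from $\Sigma''_S$ by gluing on $m$ disks, each along one arc of the free boundary. So the inclusion $\Sigma''_S\subset\Sigma'_S$ is an isotopy equivalence relative to $\partial\Sigma$, and restriction along it is a homotopy equivalence of embedding spaces. We may therefore take $H'_S:=\mathrm{Emb}(\Sigma''_S,Z')$. ∎

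*Proof of Proposition 3.1.* The base of the fibration in Lemma 3.2 does not depend on $S$. By Lemma 2.1(b) we get weak equivalences $\Phi_nE^\Gamma\to\Phi_nH$ for all $n\le\infty$, natural in $n$. Now apply Lemmas 3.3 and 2.1(a). ∎

## 4 Spaces of circles in the complement of a surface

In this section $M$ is a compact connected 4-manifold, possibly closed.

### 4.1 Complements of punctured surfaces

Let $e\colon\Sigma\hookrightarrow M$ be a neat embedding whose meridians are null homotopic in its complement. The open sets
$$C_S:=\operatorname{int}M\setminus e(\Sigma_S)$$
form a diagram under inclusion. Write $\mathrm{Conf}_j$ for the ordered configuration space of $j$ points, and $I_j$ for a disjoint union of $j$ compact intervals.

**Lemma 4.1.** *The diagrams $S\mapsto\mathrm{Conf}_j(C_S)$ and $S\mapsto\mathrm{Emb}(I_j,C_S)$ converge, and have exponent $\le j$ at every basepoint.*

*Proof.* Let $y\subset C_\emptyset$ be a finite set. We first show that $S\mapsto C_S\setminus y$ converges and has exponent $\le1$.

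Take a tubular neighborhood of $e(\Sigma)$ that avoids $y$, and let $N_i\cong\operatorname{int}A_i\times\mathbb R^2$ be its part over $\operatorname{int}A_i$. Then $C_S\setminus y$ is the union of the open set $C_\emptyset\setminus y$ and the pairwise disjoint open sets $N_i$ with $i\in S$. Moreover,
$$N_i\cap C_\emptyset\cong\operatorname{int}A_i\times(\mathbb R^2\setminus0).$$
For each $i$ pick a normal disk in every component of $N_i$. Let $K_S$ be the space obtained from $C_\emptyset\setminus y$ by attaching these disks, for $i\in S$, as 2-cells along their boundaries. The natural map $K_S\to C_S\setminus y$ is a weak equivalence, as one sees by comparing the two homotopy pushouts.

The attaching circles are meridians. They are null homotopic in $C_\emptyset$, and hence in $C_\emptyset\setminus y$ by general position. Fix null homotopies for the cells with index $n+1$. They define retractions $K_{S\cup\{n+1\}}\to K_S$ that are natural in $S\subseteq[n]$. So $K$ splits, and the claim follows from Lemma 2.1(a) and (d).

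Forgetting the last point is a fibration $\mathrm{Conf}_{j+1}(C_S)\to\mathrm{Conf}_j(C_S)$. Its diagram of fibers over $y\in\mathrm{Conf}_j(C_\emptyset)$ is $S\mapsto C_S\setminus y$. The statement for configuration spaces follows by induction from Lemma 2.1(b) and (c).

Finally, evaluation at the midpoints is a fibration $\mathrm{Emb}(I_j,C_S)\to\mathrm{Conf}_j(C_S)$. Taking unit tangent vectors at the midpoints gives an objectwise weak equivalence from each diagram of fibers to the constant diagram $(S^3)^j$. A constant diagram converges and has exponent $0$, so Lemma 2.1 applies once more. ∎

Now let $Q$ be a disjoint union of $m$ circles. Choose pairwise disjoint sets $J_0,J_1,\dots\subset Q$, each consisting of one closed interval in every circle. For $R\ne\emptyset$ we then have $Q_R\cong I_{m|R|}$. Define diagrams $F$ and $F^r$ by
$$F_S:=\mathrm{Emb}(Q,C_S),\qquad F^r_S:=\operatorname*{holim}_{\emptyset\ne R\subseteq[r]}\mathrm{Emb}(Q_R,C_S). \tag{4.1}$$

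**Proposition 4.2.** *The diagram $F$ converges.*

*Proof.* By Theorem 2.2(3) the maps $F_S\to F^r_S$ are $r$-connected. So $F\to\operatorname{holim}_rF^r$ is an objectwise weak equivalence. Its target is a homotopy limit of diagrams that converge by Lemma 4.1. Apply Lemma 2.1(d). ∎

### 4.2 Drilling out circles

Suppose that $U\colon\Sigma\hookrightarrow M$ has immersed duals, and let $c\colon Q\hookrightarrow\operatorname{int}M\setminus U(\Sigma)$. Write $E^\flat(M;c)\subset E^\flat(M)$ for the subdiagram of embeddings that avoid $c(Q)$. Let $F$ be the diagram (4.1) for $e=U$, based at $c$.

**Proposition 4.3.** *The map $\Phi_\infty E^\flat(M;c)\to\Phi_\infty E^\flat(M)$ is a weak equivalence. For finite $n$ and $k\ge1$ there are exact sequences, natural in $n$,*
$$\pi_k\Phi_nF\longrightarrow\pi_k\Phi_nE^\flat(M;c)\longrightarrow\pi_k\Phi_nE^\flat(M).$$

*Proof.* Consider the diagram of disjoint pairs
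$$\widehat E_S:=\big\{(e,c')\in E^\flat(M)_S\times\mathrm{Emb}(Q,\operatorname{int}M)\;:\;e(\Sigma_S)\cap c'(Q)=\emptyset\big\},$$
based at $(U,c)$. Both of its projections are objectwise fibrations.

The projection to $\mathrm{Emb}(Q,\operatorname{int}M)$ has constant base, and its diagram of fibers over $c$ is $E^\flat(M;c)$. By Lemma 2.1(b), the map $\Phi_nE^\flat(M;c)\to\Phi_n\widehat E$ is a weak equivalence for all $n\le\infty$.

For the projection to $E^\flat(M)$, the diagram of fibers over $e\in\mathrm{Emb}^\flat(\Sigma,M)$ is
$$S\mapsto\mathrm{Emb}\big(Q,\operatorname{int}M\setminus e(\Sigma_S)\big).$$
Taking $e=U$ in Lemma 2.1(b) gives the exact sequences. Every $e\in\mathrm{Emb}^\flat(\Sigma,M)$ has null homotopic meridians, so all these diagrams converge by Proposition 4.2. Thus $\Phi_\infty\widehat E\to\Phi_\infty E^\flat(M)$ is a weak equivalence by Lemma 2.1(c). ∎

**Remark 4.4.** The same proof works when $Q$ is a point, using Lemma 4.1. Suppose $M$ is closed, and let $X$ be the complement of a small open ball away from $U(\Sigma)$. Then $\Phi_\infty E^\flat(X)\to\Phi_\infty E^\flat(M)$ is a weak equivalence. So a family in $\mathrm{Emb}^\flat(\Sigma,M)$ that is trivial in $T_\infty\mathrm{Emb}(\Sigma,M)$ can be deformed into $X$ in such a way that it is trivial in $T_\infty\mathrm{Emb}(\Sigma,X)$. By Theorem A the deformed family is trivial in $M\#W_1\#\cdots\#W_m$.

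## 5 From immersed duals to a common dual

We return to the setting (1.1) and put $M:=X\natural D^4$.

### 5.1 Surgery on the meridians

In the $i$-th chart of Section 2.2 let $\mu_i:=0\times\{|y|=\tfrac12\}$. This meridian bounds the open disk $\delta_i:=0\times\{|y|<\tfrac12\}$. Let $z\mapsto(\xi(z),s(z))$ be a radial diffeomorphism from $\mathbb R^3$ onto the open ball of radius $\frac14$ in $\mathbb R^2\times\mathbb R$. We frame $\mu_i$ by
$$S^1\times\mathbb R^3\to\operatorname{int}B,\qquad(\theta,z)\mapsto\big(\xi(z),(\tfrac12+s(z))\,\theta\big).$$
Let $\mu$ be the union of these framed circles.

Put $v_0:=(0,0,-1)\in S^2$. By (2.1), the union
$$\Gamma_i:=\delta_i\cup(\mathbb R^2\times\{v_0\})\subset M_\mu$$
is a smoothly embedded sphere. Its normal bundle is trivialized by the $\xi$-directions over $\delta_i$, and by $T_{v_0}S^2$ over $\mathbb R^2\times\{v_0\}$. On the overlap these trivializations differ by a positive scalar, so the normal bundle is trivial.

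The $\Gamma_i$ are disjoint and lie in the surgered copy of $B$. Each meets $U(\Sigma)$ transversely and only at $U(p_i)$. Hence Section 3 applies to $Z=M_\mu$.

**Lemma 5.1.** *There is a diffeomorphism $\varphi$ of $M$, equal to the identity near $U(\Sigma)\cup\partial M$, such that the framed circles $\gamma:=\varphi(\mu)$ lie in $M\setminus X$, and $M_\gamma\cong X^{\mathrm{st}}$ by a diffeomorphism that is the identity on $X$.*

*Proof.* Choose small round circles $\gamma_i$ in disjoint balls in $M\setminus X$. The punctured sphere $G_i$ gives a null homotopy of $\mu_i$ in the connected manifold $\operatorname{int}M\setminus U(\Sigma)$. We continue it to a homotopy from $\mu_i$ to $\gamma_i$. Capping off the track with $\delta_i$ and with the small disk bounded by $\gamma_i$ gives a sphere homotopic to $G_i$, up to orientation.

By general position these homotopies can be perturbed to an isotopy of the union of the circles. Extend it to an ambient isotopy with compact support in $\operatorname{int}M\setminus U(\Sigma)$, and let $\varphi$ be its end.

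The velocity vector and the framing of a circle together trivialize $TM$ along it. For the framing induced by an embedded disk, as for $\mu_i$, this trivialization differs from one that extends over the disk by the generator of $\pi_1SO(4)$. Consequently, the framing carried to $\gamma_i$ is the one induced by its small disk exactly when $TM$ is trivial over the capped-off track, that is, when $w_i=0$.

Surgery on a small circle with the disk framing is connected sum with $S^2\times S^2$. With the other framing it is connected sum with the nontrivial bundle [Wal64]. ∎

The stabilization map of diagrams therefore factors as
$$E^\flat(X)\longrightarrow E^\flat(M;\gamma)\longrightarrow E(M_\gamma)\cong E(X^{\mathrm{st}}). \tag{5.1}$$
Since $\varphi$ fixes $U$, it identifies the second map, as a map of based diagrams, with the inclusion
$$\sigma\colon E^\flat(M;\mu)\longrightarrow E(M_\mu).$$

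### 5.2 Surfaces that are standard near the meridians

Define a subdiagram of $E^\flat(M)$ by
$$E^B_S:=\big\{e\in E^\flat(M)_S\;:\;e|_D=U|_D,\ \ e^{-1}(B)=D\big\}.$$
These embeddings avoid $\mu$, and in $M_\mu$ they meet $\Gamma$ only at the points $U(p_i)$. So we have a commutative diagram of inclusions
$$\begin{array}{ccccc}
E^B&\xrightarrow{\ \iota\ }&E^\flat(M;\mu)&\xrightarrow{\ \rho\ }&E^\flat(M)\\
\big\downarrow&&\big\downarrow{\scriptstyle\sigma}&&\\
E^\Gamma&\longrightarrow&E(M_\mu)&&
\end{array} \tag{5.2}$$

**Lemma 5.2.** *The composite $\rho\iota$ induces weak equivalences on $\Phi_n$ for all $n\le\infty$.*

*Proof.* Let $E^D\subset E^\flat(M)$ be defined by the single condition $e|_D=U|_D$. It is the diagram of fibers of the restriction to the constant diagram $\mathrm{Emb}(D,\operatorname{int}M)$. By Lemma 2.1(b), its inclusion induces weak equivalences on all $\Phi_n$. It remains to show that each inclusion $E^B_S\subset E^D_S$ is a weak equivalence.

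Let $h_t$ be the flow of the vector field given in each chart by $(x,y)\mapsto\beta(x,y)\,(0,y)$, where $\beta\ge0$ has compact support and equals $1$ on $D^2\times D^2$. This flow fixes $U(\Sigma)$ pointwise. For $t\ge0$ the set $h_t^{-1}(B)$ is given in each chart by $|x|\le1$ and $|y|\le\exp(-t)$. So composition with $h_t$ preserves both $E^D_S$ and $E^B_S$.

Now take a compact family in $E^D_S$. Its members agree with $U$ to first order along $\partial D$. Hence there is an open neighborhood $O$ of $D$ such that all of them map $O\setminus D$ into the region $|x|>1$ of the charts. The images of $\Sigma_S\setminus O$ lie in a compact set disjoint from $U(D)=\bigcap_t h_t^{-1}(B)$. For large $t$ the flow therefore carries the whole family into $E^B_S$. Thus every map of pairs $(D^j,S^{j-1})\to(E^D_S,E^B_S)$ deforms into $E^B_S$. ∎

### 5.3 The proofs of Theorem A and Corollary B

*Proof of Theorem A.* By Corollary 2.3 and (5.1), it suffices to show that $\Phi_\infty\sigma$ is null.

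Apply $\Phi_\infty$ to (5.2). The map $\Phi_\infty\rho$ is a weak equivalence by Proposition 4.3, and $\Phi_\infty(\rho\iota)$ is one by Lemma 5.2. Hence $\Phi_\infty\iota$ is a weak equivalence, and every map from a CW complex to $\Phi_\infty E^\flat(M;\mu)$ lifts through it up to homotopy. On the other hand, $\Phi_\infty(\sigma\iota)$ factors through $\Phi_\infty E^\Gamma$, which is weakly contractible by Proposition 3.1. So $\Phi_\infty\sigma$ is null.

For (1), the given homotopy lifts $K$ to the homotopy fiber. This lift becomes null homotopic after stabilization, and we project the null homotopy to $\mathrm{Emb}(\Sigma,X^{\mathrm{st}})$. Statement (2) follows from the map between the two long exact sequences of $\eta$, since stabilization is trivial on $\pi_k$ and $\pi_{k-1}$ of the fibers. ∎

*Proof of Corollary B.* Knudsen and Kupers [KnK24, Thm. 3.18] show that the tower can be computed in the category of formally smooth manifolds. In particular, $\eta$ factors up to homotopy through $\mathrm{Emb}^f(\Sigma,X)$, where we may replace $X$ by its interior since $\Sigma$ is closed. Now apply Theorem A(1). ∎

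**Corollary 5.3.** *Let $P$ be a CW complex of dimension $n$, and let $K,K'\colon P\to\mathrm{Emb}^\flat(\Sigma,X)$ be families with $\eta K\simeq\eta K'$. Then $K$ and $K'$ become homotopic after applying $X\mapsto X^{\mathrm{st}}$ at most $n+1$ times.*

*Proof.* Replace $\eta$ functorially by a fibration. We must lift a map $P\times[0,1]\to T_\infty\mathrm{Emb}(\Sigma,X)$ relative to $P\times\{0,1\}$. The relative cells have dimensions $1,\dots,n+1$.

Suppose that after $i-1$ stabilizations we have a lift to $\mathrm{Emb}^\flat$ over the relative $(i-1)$-skeleton. Given an $i$-cell, let $e$ be the value of the lift at a point of its boundary. The obstruction to extending over the cell is a map from $S^{i-1}$ to the homotopy fiber over $\eta(e)$. The embedding $e$ has immersed duals with the parities $w_1,\dots,w_m$, so Theorem A applies with $e$ in place of $U$ and with the same stabilization. Hence one further stabilization lets us extend over all $i$-cells at once. The extension has values in $\mathrm{Emb}^\flat$, because this is a union of path components. ∎

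## 6 On homotopy groups of spaces of surfaces

### 6.1 A finite number of punctures: proof of Theorem C

Fix $k\ge1$ and put $N:=1+m\binom{k+5}{2}$. Let $F$ be the diagram (4.1) for $U\colon\Sigma\hookrightarrow M$, based at $\mu$.

**Lemma 6.1.** *The map $\pi_k\Phi_NF\to\pi_k\Phi_1F$ is trivial.*

*Proof.* Let $q:=k+3$. The maps $F_S\to F^q_S$ are $q$-connected. By Lemma 2.1(e), the map $\Phi_1F\to\Phi_1F^q$ is $(k+1)$-connected, and so it is injective on $\pi_k$. It therefore suffices to show that $F^q$ has exponent $\le N-1$.

By (A.1), the diagram $F^q$ is the top of a finite tower of objectwise fibrations, whose diagrams of fibers are
$$S\mapsto\prod_{R\subseteq[q],\ |R|=p+1}\Omega^p\,\mathrm{Emb}(Q_R,C_S),\qquad 0\le p\le q.$$
Loops and products commute with $\Phi_n$, so they preserve upper bounds on exponents. Since $Q_R\cong I_{m(p+1)}$, Lemma 4.1 shows that the $p$-th diagram has exponent $\le m(p+1)$. By Lemma 2.1(b), the exponent of $F^q$ is at most
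$$\sum_{p=0}^{q}m(p+1)=m\binom{k+5}{2}=N-1. \qquad∎$$

*Proof of Theorem C.* Let $\alpha\in\pi_k\mathrm{Emb}(\Sigma,X)$ vanish in $\pi_kT_r\mathrm{Emb}(\Sigma,X)$. Since $r\ge N+k+1$, Corollary 2.3 shows that $\alpha$ lifts to $\pi_k\Phi_NE^\flat(X)$. Let $a\in\pi_k\Phi_NE^\flat(M;\mu)$ be the image of such a lift under (5.1) and $\varphi^{-1}$. The projection from $\Phi_NE(M_\mu)$ to $\mathrm{Emb}(\Sigma,M_\mu)$ factors through $\Phi_0E(M_\mu)$. So it suffices to show that $\sigma(a)$ vanishes in $\pi_k\Phi_0E(M_\mu)$.

By Lemma 5.2 there is a class $b\in\pi_k\Phi_NE^B$ with $\rho\iota(b)=\rho(a)$. By Proposition 4.3, the class $a\cdot\iota(b)^{-1}$ comes from $\pi_k\Phi_NF$. Lemma 6.1 then shows that $a$ and $\iota(b)$ have the same image in $\pi_k\Phi_1E^\flat(M;\mu)$.

By (5.2), the image of $\sigma(a)$ in $\pi_k\Phi_1E(M_\mu)$ therefore comes from $\pi_k\Phi_1E^\Gamma$. This group maps trivially to $\pi_k\Phi_0E^\Gamma$ by Proposition 3.1. ∎

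### 6.2 Finite generation: proof of Theorem D

We combine Theorem C with a standard finiteness argument for the stages of the tower, as in [Kup19].

*Proof of Theorem D.* The class of virtually polycyclic groups is closed under subgroups, quotients and extensions, and its members are finitely generated. Call a space *tame* if all its groups $\pi_j$ with $j\ge1$, at all basepoints, are virtually polycyclic.

In a fibration with tame base, the total space is tame if and only if all fibers are. By induction over cells, a space of sections over a finite CW pair is tame whenever the fibers are.

Each $\mathrm{Conf}_j(\operatorname{int}X)$ has the homotopy type of a finite complex with finite fundamental group $(\pi_1X)^j$. It is therefore tame, by Serre's finiteness theorem applied to the universal cover. The total space of the bundle of 2-frames in $TX$ is tame for the same reason.

Now $T_1\mathrm{Emb}(\Sigma,X)$ is a space of sections over $(\Sigma,\partial\Sigma)$ whose fiber is that total space. For $j\ge2$, the homotopy fiber of $T_j\to T_{j-1}$ over the basepoint is a space of sections over the unordered configuration space of $j$ points in $\Sigma$, fixed near the diagonal and the boundary. Its fibers are total homotopy fibers of cubes of configuration spaces of $X$ [Wei99, §§9–10]. The base is equivalent to a finite CW pair, so these section spaces are tame. Hence $\pi_kT_r\mathrm{Emb}(\Sigma,X)$ is virtually polycyclic for all $k,r\ge1$.

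By Theorem C, for large $r$ the image of $\pi_k\mathrm{Emb}(\Sigma,X)$ in $\pi_k\mathrm{Emb}(\Sigma,X^{\mathrm{st}})$ is a quotient of its image in $\pi_kT_r\mathrm{Emb}(\Sigma,X)$. So it is virtually polycyclic. ∎

**Remark 6.2.** The stabilization cannot be omitted from Theorems A, C or D. Fix $k\ge2$. By [AR25, §1] there is a closed simply connected 4-manifold $Z$ with a sphere of square $\pm1$ at which $\pi_k\mathrm{Emb}(S^2,Z)$ has infinite rank. The complement of such a sphere is simply connected, so (1.1) holds in the punctured manifold $X$. The two restriction fibrations of $\mathrm{Emb}(S^2\sqcup\mathrm{pt},Z)$ show that $\pi_k\mathrm{Emb}(S^2,X)$ also has infinite rank. This settles the claim for Theorems C and D.

Suppose the source of the map in Theorem A were weakly contractible. Then $\pi_j\mathrm{Emb}(S^2,X)\cong\pi_jT_\infty$ for all $j\geq1$, and these groups are countable. A tower of countable abelian groups is either Mittag-Leffler or has uncountable $\lim^1$ [Gra66]. By the Milnor sequence, the towers $(\pi_jT_r)_r$ with $j\ge2$ would thus be Mittag-Leffler, and $\pi_k\mathrm{Emb}(S^2,X)\cong\lim_r\pi_kT_r$. A countable limit of a Mittag-Leffler tower injects into one of its terms. These terms are finitely generated, which is a contradiction.

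## A On homotopy limits of punctured cubes

For general properties of homotopy limits we refer to [BK72]. A point of $L_nY$ can be described as a family of maps $\Delta^S\to Y_S$, for $\emptyset\ne S\subseteq[n]$, that is compatible with inclusions of faces. Here $\Delta^S$ is the simplex with vertex set $S$.

Let $L_n^{(p)}Y$ be the space of such families defined only for $|S|\le p+1$. Then $L_n^{(-1)}Y$ is a point and $L_n^{(n)}Y=L_nY$. For a based diagram there are natural fibration sequences
$$\prod_{S\subseteq[n],\ |S|=p+1}\Omega^pY_S\longrightarrow L_n^{(p)}Y\longrightarrow L_n^{(p-1)}Y. \tag{A.1}$$

*Proof of Lemma 2.1.* (a) Separating the subsets that contain $n+1$ identifies $L_{n+1}Y$ with the homotopy pullback of
$$L_nY\longrightarrow L_n\big(S\mapsto Y_{S\cup\{n+1\}}\big)\longleftarrow Y_{\{n+1\}}.$$
The splitting gives a map from this to the homotopy pullback $P_n$ of
$$L_nY\longrightarrow L_nY'\longleftarrow Y'_\emptyset ,$$
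and the projection $L_{n+1}Y\to L_nY$ factors through $P_n$.

Since $L_nY\to L_nY'$ is a weak equivalence, so is $P_n\to Y'_\emptyset$. The composite $Y_\emptyset\to P_n\to Y'_\emptyset$ is a weak equivalence by assumption. Hence $Y_\emptyset\to P_n$ is one as well.

We obtain a tower of spaces under $Y_\emptyset$,
$$\cdots\to L_{n+1}Y\to P_n\to L_nY\to P_{n-1}\to\cdots .$$
Its homotopy limit can be computed from either the $L_nY$ or the $P_n$, so $Y$ converges. Moreover, $\Phi_{n+1}Y\to\Phi_nY$ factors through the weakly contractible space $\operatorname{hofib}(Y_\emptyset\to P_n)$. So $Y$ has exponent $\le1$.

(b) Homotopy limits commute with homotopy fibers, which gives the fibration sequences. The indexing posets are contractible, so $\Phi_n$ of a constant diagram is weakly contractible.

For the exponents, take a class in $\pi_j\Phi_{n+a'+a''}Y$. Its image in $\pi_j\Phi_{n+a'}Y$ vanishes in $\pi_j\Phi_{n+a'}Y''$, so it comes from $\pi_j\Phi_{n+a'}Y^y$. It therefore vanishes in $\pi_j\Phi_nY$.

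(c) Consider the square
$$\begin{array}{ccc}Y_\emptyset&\longrightarrow&L_\infty Y\\ \big\downarrow&&\big\downarrow\\ Y''_\emptyset&\longrightarrow&L_\infty Y''.\end{array}$$
The map between vertical homotopy fibers over $y\in Y''_\emptyset$ is $Y^y_\emptyset\to L_\infty Y^y$. This is a weak equivalence for every $y$, so the square is homotopy cartesian. Both claims follow.

(d) Homotopy limits preserve objectwise weak equivalences and commute with each other.

(e) We may assume that the map of diagrams is an objectwise fibration. A fiber of the induced map on $L_n$ is then a space of compatible lifts over the faces of $\Delta^{[n]}$. These faces have dimension at most $n$, and the fibers of the given maps are $(r-1)$-connected. By induction over the faces, the space of lifts is $(r-n-1)$-connected. This proves the first claim. The second follows by comparing the fibration sequences that define $\Phi_n$. ∎

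## References

- [AKMRS19] D. Auckly, H. J. Kim, P. Melvin, D. Ruberman and H. Schwartz, *Isotopy of surfaces in 4-manifolds after a single stabilization*, Adv. Math. 341 (2019), 609–615.
- [AR25] D. Auckly and D. Ruberman, *Families of diffeomorphisms, embeddings, and positive scalar curvature metrics via Seiberg–Witten theory*, arXiv:2501.11892.
- [BK72] A. K. Bousfield and D. M. Kan, *Homotopy limits, completions and localizations*, Lecture Notes in Math. 304, Springer, 1972.
- [Cer61] J. Cerf, *Topologie de certains espaces de plongements*, Bull. Soc. Math. France 89 (1961), 227–380.
- [Cer68] J. Cerf, *Sur les difféomorphismes de la sphère de dimension trois ($\Gamma_4=0$)*, Lecture Notes in Math. 53, Springer, 1968.
- [CK26] J. C. Cha and B. Kim, *Smoothing topological isotopy of surfaces in 4-manifolds with a boundary geometric dual*, arXiv:2609.28598.
- [Gab20] D. Gabai, *The 4-dimensional light bulb theorem*, J. Amer. Math. Soc. 33 (2020), 609–652.
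- [GOP26] D. Galvin, P. Orson and M. Powell, *Smooth stable isotopy of topologically isotopic surfaces*, arXiv:2606.06299.
- [GK15] T. G. Goodwillie and J. R. Klein, *Multiple disjunction for spaces of smooth embeddings*, J. Topol. 8 (2015), 651–674.
- [GW99] T. G. Goodwillie and M. Weiss, *Embeddings from the point of view of immersion theory: Part II*, Geom. Topol. 3 (1999), 103–118.
- [Gra66] B. Gray, *Spaces of the same $n$-type, for all $n$*, Topology 5 (1966), 241–243.
- [HKM23] K. Hayden, S. Kang and A. Mukherjee, *One stabilization is not enough for closed knotted surfaces*, arXiv:2304.01504.
- [KnK24] B. Knudsen and A. Kupers, *Embedding calculus and smooth structures*, Geom. Topol. 28 (2024), 353–392.
- [KT21] D. Kosanović and P. Teichner, *A space level light bulb theorem in all dimensions*, arXiv:2105.13032.
- [KrK22] M. Krannich and A. Kupers, *The Disc-structure space*, arXiv:2205.01755.
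- [Kup19] A. Kupers, *Some finiteness results for groups of automorphisms of manifolds*, Geom. Topol. 23 (2019), 2277–2333.
- [Pal60] R. S. Palais, *Local triviality of the restriction map for embeddings*, Comment. Math. Helv. 34 (1960), 305–312.
- [TW15] S. Tillmann and M. S. Weiss, *Occupants in manifolds*, arXiv:1503.00498.
- [Wal64] C. T. C. Wall, *Diffeomorphisms of 4-manifolds*, J. London Math. Soc. 39 (1964), 131–140.
- [Wei99] M. Weiss, *Embeddings from the point of view of immersion theory: Part I*, Geom. Topol. 3 (1999), 67–101.
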